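# Positive Ricci curvature over arbitrary simply connected orbit spaces

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We show that for each $n\ge5$ there is a number $q(n)$ such that every closed simply connected $n$-manifold has a weighted metric of positive $q(n)$-Bakry–Émery Ricci curvature. These manifolds therefore all satisfy a single curvature-dimension condition $CD(1,N)$. A relative version gives invariant metrics of positive Ricci curvature on simply connected $G$-manifolds of cohomogeneity $n$ with isolated singular orbits and no exceptional orbits, provided the principal orbit has finite fundamental group and dimension at least $q(n)$.*

## §1 Introduction

Let a compact connected Lie group $G$ act smoothly on a closed connected manifold $M$. We study when $M$ has an invariant metric of positive Ricci curvature. In cohomogeneity one, Grove and Ziller [GZ] showed that this happens exactly when $\pi_1(M)$ is finite. In higher cohomogeneity, the general existence theorems assume that the orbit space is already Ricci positive (see [N], [Po], [BW2], [SW]). This hypothesis is hard to verify, as it is not known which simply connected manifolds admit positive Ricci curvature.

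Suppose that the cohomogeneity $n$ is greater than one, and that there are finitely many non-principal orbits, all singular. Write $G/K$ for the principal orbit. By [BW1], each singular orbit has a neighbourhood $D^{r+1}\times_L G/K$, where $L$ is $U(1)$, $N_{SU(2)}U(1)$ or $SU(2)$, acting freely and linearly on $S^r$. The complement $M^0$ of these neighbourhoods is a $G/K$-bundle over a compact $n$-manifold $B$, whose boundary components are the spaces $S^r/L$.

Using Perelman's metrics [P] on punctured spheres, Wraith [W] found Ricci positive examples with arbitrarily many singular orbits for $n=3,5$, and asked about other cohomogeneities. We show that once the principal orbit is large compared with $n$, no geometric hypothesis on $B$ is needed.

**Theorem 1.1.** *For each $n\ge5$ there is a number $q(n)$ with the following property. Let $M$ be a closed simply connected $G$-manifold of cohomogeneity $n$ with finitely many non-principal orbits, all singular. If $\pi_1(G/K)$ is finite and $\dim G/K\ge q(n)$, then $M$ admits an invariant metric of positive Ricci curvature.*

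The threshold is independent of the number of singular orbits and of the topology of $B$. For instance, let $n$ be odd and $G=SU(k)$ with $k$ large. The theorem applies to all fibre connected sums of copies of $S^{n+1}\times_{U(1)}G$, where $U(1)$ acts by the suspended Hopf action. Each copy contributes two singular orbits.

The volume of the orbits acts as a weight on $B$. Recall that the Bakry–Émery tensors of a weighted metric $(g,f)$ are
$$\mathrm{Ric}_f=\mathrm{Ric}+\nabla^2f,\qquad \mathrm{Ric}_f^q=\mathrm{Ric}_f-\tfrac1q\,df\otimes df .$$
The inequality $\mathrm{Ric}^q_f\ge g$ is equivalent to the curvature-dimension condition $CD(1,n+q)$. Our central result is

**Theorem 1.2.** *For each $n\ge5$ there is a number $q(n)$ such that every closed simply connected $n$-manifold admits a weighted metric with $\mathrm{Ric}_f^{q(n)}>0$.*

This removes the curvature assumption on the base from the theorems of Nash and Poor.

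**Corollary 1.3.** *Let $F$ be a closed Ricci positive manifold with $\dim F\ge q(n)$. Every $F$-bundle with structure group $\mathrm{Isom}(F)$ over a closed simply connected $n$-manifold admits positive Ricci curvature. In particular, all closed simply connected $n$-manifolds are Gromov–Hausdorff limits of Ricci positive manifolds of one fixed dimension.*

The closest earlier results concern particular families. Reiser and Tripaldi [RT] proved weighted surgery theorems, and obtained $\mathrm{Ric}_f>0$ on all simply connected spin 5-manifolds. Li [Li] obtained $\mathrm{Ric}_f>0$ on all homotopy spheres of dimension at least seven.

On a closed manifold, $\mathrm{Ric}_f>0$ implies $\mathrm{Ric}^q_f>0$ for some $q$ depending on the metric. Prescribing $q$ in advance is a different matter. For fixed $N$, the $CD(1,N)$ spaces satisfy uniform Bishop–Gromov and diameter bounds, and form a precompact class. By Theorem 1.2, one such class contains every simply connected diffeomorphism type in dimension $n$. Thus no argument valid for all smooth $CD(1,N)$ spaces, even with constants depending on $N$, can obstruct positive Ricci curvature on a simply connected manifold of dimension at least five.

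Both the fundamental group and the size of $q$ matter.

* No single $q$ serves all $n$-manifolds $B$ with finite fundamental group. Otherwise $B\times S^q$ would be Ricci positive, and [KW] would give a nilpotent subgroup of bounded index in every finite group.
* For $q<4$ the $\alpha$-invariant obstructs $\mathrm{Ric}^q_f>0$ ([RT; Proposition A.2]). Hence, by [Lo], the free $SU(2)$-manifold $K3\times K3\times SU(2)$ has no invariant Ricci positive metric.

All three results follow from

**Proposition 1.4.** *Let $n\ge5$, and let $\mathcal P$ be a finite set of closed connected Riemannian $(n-1)$-manifolds $(P,g_P)$ with $\mathrm{Ric}\ge n-2$. There is a number $q=q(n,\mathcal P)$ with the following property. Let $B$ be a compact simply connected $n$-manifold whose boundary components are identified with members of $\mathcal P$. Then $B$ has a weighted metric with $\mathrm{Ric}_f^q>0$ such that, on a collar $[s_0,s_1]\times P$ of each boundary component $\{s_0\}\times P$, the function $f$ is constant and*
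$$g=ds^2+\epsilon^2\sin^2(s/\epsilon)\,g_P,\qquad 0<s_0<s_1<\epsilon .$$

**Proof of Theorem 1.2 and Corollary 1.3.** The theorem is the case $\partial B=\emptyset$. For the corollary, put $d=\dim F$, choose a connection, and give the fibres the metrics $\nu^2e^{-2f/d}g_F$. By the submersion formulas, as $\nu\to0$ the horizontal Ricci curvature tends to $\mathrm{Ric}_f^d$, the mixed terms tend to zero, and the vertical terms grow like $\nu^{-2}$. (See [Lo] and [RT; Appendix A].) $\square$

**Proof of Theorem 1.1.** The singular orbits have codimension greater than two, so $M^0$ and $B$ are simply connected. For given $n$ there are finitely many quotients $S^r/L$, all with sectional curvature at least one. Apply Proposition 1.4 to $B$. A normal homogeneous metric $g_0$ on $G/K$ has $\sec\ge0$, and has $\mathrm{Ric}>0$ because $\pi_1(G/K)$ is finite. Construct a metric on $M^0$ as in the previous proof, using the Hopf connections over the collars.

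On $D^{r+1}\times G/K$, take the product of the ball of radius $s_1$ in the sphere of radius $\epsilon$ with $\nu^2e^{-2f/d}g_0$. The quotient by $L$ has $\sec\ge0$. To see that it has $\mathrm{Ric}>0$, it is enough to find a positively curved plane through each non-zero $L$-horizontal vector $(v,w)$.

* If $v\ne0$, use a horizontal vector $(v',0)$ with $v'$ independent of $v$.
* If $v=0$ and we are away from the origin, choose $w'$ with $\sec(w,w')>0$. As $L$ acts freely on the first factor there, $w'$ can be completed to a horizontal vector $(v',w')$.
* If $v=0$ at the origin, the vector is tangent to the singular orbit. This is totally geodesic and normal homogeneous with finite fundamental group, so it is Ricci positive.

Over the collar, the two metrics have the same base and horizontal distribution, and their fibre metrics differ by a relative error $O(\nu^2)$ in $C^2$. Interpolating with a fixed cut-off function changes the horizontal and mixed Ricci curvatures by $o(1)$, and the vertical ones by $O(1)$. So the result is Ricci positive for small $\nu$. $\square$

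To prove Proposition 1.4 we split $B$ into two pieces. The first is a very large $D^{n-2}\times S^2$. The second carries all the topology, and is spread along the boundary of the first in a layer of bounded thickness and bounded local complexity. A more complicated $B$ only makes the layer wider. This decomposition is the main new ingredient, and is constructed in §2. In §3 we extend a weighted metric over all handles of a given index simultaneously, at a cost in $q$ which does not depend on their number.

The proof uses compactness, and gives no explicit value of $q(n)$. It leaves the following

**Open question.** *Can $q(n)$ be chosen independently of $n$?*

## §2 Spreading a manifold into a thin layer

Fix $n$ and $\mathcal P$. All objects below depend on $B$.

**Definition 2.1.** *A quantity is bounded if it has a bound independent of $B$. In the same spirit:*

*(a) a Riemannian manifold is bounded if its curvature and each derivative of its curvature are bounded, its injectivity radius is bounded below, and its boundary has a collar with corresponding bounds;*

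*(b) a diffeomorphism is bounded if each derivative of it and of its inverse is bounded, and an embedding is bounded if it extends to such a diffeomorphism onto a tubular neighbourhood of definite width;*

*(c) a triangulation is bounded if its vertex degrees are bounded;*

*(d) a family of subsets is bounded if their diameters are bounded and each unit ball meets boundedly many of them;*

*(e) a handle decomposition is bounded if, for each $j$ in turn, the $j$-handles are attached along a bounded embedding of a disjoint union of copies of $S^{j-1}\times D^{n-j}$.*

We use two standard facts of bounded geometry (compare [A], [MW]). First, bounded data on balls of bounded radius form a precompact set in the smooth topology. So a general position argument, isotopy or handle move which is always possible within such a ball can be performed with bounded result. Second, a bounded family splits into boundedly many subfamilies, each having its members as far apart as we wish. A bounded family of local operations can therefore be performed in boundedly many rounds, again with bounded result.

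For large $R$, let $E_R\cong D^3$ be the solid cylinder $[-R,R]\times D^2$ with two fixed smooth caps. Put
$$Y_0=S^{n-3}(R)\times E_R,\qquad N=\partial Y_0,\qquad X=D^{n-2}\times\partial E_R,$$
so that $X\cup_NY_0=S^n$. A *meridian* of $N$ is a circle $\{x\}\times\{z\}\times S^1$ with $|z|\le R-1$. Our objective in this section is

**Proposition 2.2.** *For each $B$ as in Proposition 1.4 and all sufficiently large $R$, there is a diffeomorphism $B\cong X\cup_NY$. Here $Y$ has a bounded handle decomposition on $N$ with no handles of index 0 or 1, and all its 2-handles are attached along meridians. The identification of the components of $\partial Y\setminus N=\partial B$ with members of $\mathcal P$ is bounded.*

The size of $R$ depends on $B$, but the bounds depend on neither.

**Lemma 2.3.** (Compare [MW].) *A bounded manifold has a bounded smooth triangulation and a bounded handle decomposition. Conversely, a manifold with a bounded smooth triangulation has a bounded metric for which, after an isotopy, the simplices form a bounded family. Both statements hold relative to subsets on which the structures come from a fixed finite list.*

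**Proof.** For the first statement, fit together triangulations of charts in boundedly many rounds, and take the associated handles.

For the converse, use induction on the index of these handles. Suppose that the smooth structure near the handles of index less than $j$ has finitely many local models. The groups $\pi_j(PL/O)$ are finite, so on each $j$-handle there are finitely many extensions, up to isotopy fixed near the attaching region ([HM], [KM]). Move the given structure to a chosen representative on every $j$-handle. At the end there are finitely many local models, and a partition of unity gives the metric. $\square$

We first show that, after surgeries of dimension at most one, $B$ maps to $\mathbb R^{n-2}$ with fibres of bounded complexity. (Maps of bounded multiplicity from $n$-manifolds to $\mathbb R^n$ were constructed by Gromov [G].) All cobordisms are products along the boundary.

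**Lemma 2.4.** *There is an oriented cobordism $V_0$ from $B$ to a manifold $B'$, spin if $B$ is spin, built from handles of index at most two. Moreover, there are a triangulation $T$ of $B'$ and a map $\Phi:B'\to(0,1)^{n-2}$, affine on simplices, such that each fibre of $\Phi$ meets boundedly many simplices. Near each boundary component, $\Phi$ is constant and $T$ comes from a finite list.*

**Proof.** Use spin bordism if $B$ is spin, and oriented bordism otherwise. The null-bordant disjoint unions of members of $\mathcal P$, with their possible orientations or spin structures, form a finitely generated monoid. Choose a null-bordism of each generator, together with finitely many closed manifolds generating the $n$-dimensional bordism group as a monoid. There is then a disjoint union $Q$ of manifolds from this finite list such that $B\cup_{\partial B}Q=\partial W$.

Give $W$ a metric which is standard near each component of $Q$, and expand it conformally away from these components until it is bounded. By Lemma 2.3, $W$ has a bounded triangulation which is standard near each component of $Q$. Let $A$ be the union of $Q$ and the $(n-2)$-skeleton.

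In the double of $W$, take nested regular neighbourhoods of $A$ and $W$. The region between them is a cobordism from $B\cup Q$ to the boundary $M_1$ of the smaller neighbourhood. It is a product over $Q$, and has a handle of index $n+1-j\le2$ for each $j$-simplex of $W$ outside $A$.

We take $M_1$ to be the level set $1/2$ of the simplicial function on the barycentric subdivision which is $0$ at the vertices in $A$ and $1$ at the others. Its cells are products of simplices, and there is a cellwise affine projection $\pi:M_1\to A$. Boundedly many cells lie over each simplex of $A$. Over the interior of an $(n-2)$-simplex $\sigma\not\subset Q$, the map $\pi$ is the projection $\mathrm{int}\,\sigma\times S^2\to \mathrm{int}\,\sigma$.

Let $\phi:A\to(0,1)^{n-2}$ be affine on simplices, constant on each component of $Q$, and otherwise generic. Call an $(n-2)$-simplex *big* if $\phi$ is injective on it. The other simplices have images of dimension at most $n-3$. By general position, $n-1$ such images with no vertices in common cannot share a point. So each point lies in boundedly many of them.

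For big $\sigma$, let $\ell_\sigma$ be the least barycentric coordinate on $\sigma$. If $\delta$ is small, each point also lies in boundedly many of the shells $\phi\{\ell_\sigma\le2\delta\}$. However, the interiors of the big simplices may overlap arbitrarily often. We remedy this by merging them into one sphere.

Let $S=\partial([0,1]^{n-2}\times[0,1]^3)\cong S^n$, and choose disjoint squares $D_\sigma$ in the interior of one face of $[0,1]^3$. Identify the 2-sphere over $\sigma$ with $\partial([\delta,2\delta]\times D_\sigma)$, using boundedly many linear pieces, and write its points as $(t,z)$. Put
$$E_\sigma=\{(x,t,z):\ell_\sigma(x)\ge t\}\subset M_1,\qquad F_\sigma=\phi\{\delta\le\ell_\sigma\le2\delta\}\times D_\sigma\subset S .$$
Then $E_\sigma\cong D^{n-2}\times S^2$ and $F_\sigma\cong S^{n-3}\times D^3$, and the map $(x,t,z)\mapsto(\phi(x),z)$ identifies their boundaries. Remove the interiors of all these sets and glue, obtaining a manifold $M_2$.

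The $F_\sigma$ are standardly embedded in disjoint balls of $S$. Also, the boundary identification extends to a homeomorphism of $E_\sigma$ with $S\setminus\mathrm{int}\,F_\sigma$. Hence $M_2$ is obtained from $M_1\sqcup S$ by one 0-surgery for each big simplex. Reflecting $D_\sigma$ if necessary, these surgeries respect orientations. Add the corresponding 0-handle and 1-handles to our cobordism. Any spin structure extends over them.

The map $\phi\circ\pi$ and the projection $S\to[0,1]^{n-2}$ fit together to a map $\Phi$ on $M_2$. Each cube of a sufficiently fine grid meets boundedly many shells and boundedly many images of simplices which are not big. Its preimage is therefore a union of boundedly many convex polytopes, each with boundedly many faces. Refine these to agree along common faces, and subdivide barycentrically.

Finally, delete the product region over $Q$ and shrink the target slightly. The smooth structure on $B$ extends over the cobordism, since the handles have index at most two. $\square$

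Let $\Gamma$ be the 1-skeleton of $T$.

**Lemma 2.5.** *For all large $R$ there is a subdivision $T_R$ of $T$ such that the preimage under $R\Phi$ of each unit cube meets boundedly many simplices. Moreover, $T_R$ has a 2-dimensional subcomplex $C$ which contains its whole 1-skeleton and collapses to $\Gamma$. In each triangle $\Delta$ of $T$, exactly one triangle of $T_R$ is missing from $C$, and it contains the barycentre of $\Delta$.*

**Proof.** Cut the barycentric subdivision of $T$ along the preimage of a grid of mesh $1/R$, and subdivide barycentrically again. For large $R$, the first assertion follows from Lemma 2.4.

We build $C$ from $\Gamma$, treating the simplices $\sigma$ of $T$ with $\dim\sigma\ge2$ in order of dimension. Let $h$ be the least barycentric coordinate on $\sigma$ plus a small generic linear function. It is concave, and affine on the simplices of $T_R$. Add the interior vertices $v$ of $\sigma$ in order of increasing $h$.

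The earlier vertices in the link of $v$ in $\sigma$ span a complex homotopy equivalent to the set of directions in which $h$ decreases. By concavity this set is contractible, except at the barycentre, where it is a sphere of positive dimension. In either case the complex is connected. Choose a spanning tree in it, and add to $C$ the cone from $v$ on this tree.

The tree already lies in $C$, so this step is the inverse of a collapse. Every edge is eventually added. If $\dim\sigma=2$, the only triangle omitted is one at the barycentre. $\square$

Next we sew $B'$ to $Y_0$ along $C$, and then cancel the topology which has been created.

**Lemma 2.6.** *For all large $R$ we have $B\cong X\cup_NY$ relative to $\partial B$, where $Y$ is a bounded manifold such that*

*(i) the inclusion $N\to Y$ is a quasi-isometry with bounded constants;*

*(ii) every loop of bounded diameter in $Y$ contracts within a bounded distance of itself.*

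**Proof.** Give $B'$ the bounded metric which Lemma 2.3 associates to $T_R$. Embed $[0,R]^{n-2}$ boundedly in $S^{n-3}(R)\times[-R,R]\times\{0\}$, and regard $\Psi=R\Phi$ as a map to $Y_0$.

We will attach handles of index at most three to $V_0\sqcup D^{n+1}$, along the interior of $B'\sqcup Y_0\subset B'\sqcup\partial D^{n+1}$. The dual handles have index at least $n-2\ge3$. Thus any sphere or disc of dimension at most two in the trace of these surgeries can be pushed to the outgoing boundary by a bounded homotopy. As $n\ge5$, a bounded family of such spheres can be made into a bounded embedding there.

*Step 1.* For each $j$-simplex $c$ of $C$, in order of dimension, attach a $(j+1)$-handle representing the cell $c\times[0,1]$ of the mapping cylinder of $\Psi|_C$. These cells form a bounded family, by Lemma 2.5.

To choose the framings, fix a trivialization of $TV_0$ over $\Gamma$ which is compatible with the orientation and any spin structure. It extends over $C$. Frame the 1- and 2-handles so that this trivialization and the standard one on $D^{n+1}$ extend over them. The 2-spheres along which we attach 3-handles then have trivial normal bundles.

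The resulting cobordism satisfies
$$V_1\simeq V_0\cup\mathrm{cone}(C)\simeq V_0\cup\mathrm{cone}(\Gamma).$$
It is simply connected, and is obtained from $B$, up to homotopy, by adding cells of dimension at most two. So $H_*(V_1,B)$ is free and concentrated in degree two. The group $H_2(V_1)=H_2(V_0,\Gamma)$ and the homomorphism $w_2$ on it are independent of $R$, and $w_2=0$ in the spin case.

Since $H_2(V_0,B')=0$, this group is generated by the classes $e_\Delta$ of the triangles of $T$. By Lemma 2.5, $e_\Delta$ is represented by a sphere of bounded size near the $\Psi$-image of the barycentre of $\Delta$, namely the boundary of the prism over the missing triangle.

*Step 2.* Choose $z_1,\dots,z_l\in H_2(V_1)$ projecting to a basis of $H_2(V_1,B)$, with $w_2(z_i)=0$. In the non-spin case this is arranged by adding classes from $B$. The $z_i$ may be very long combinations of the $e_\Delta$, so we cannot kill them directly by bounded surgeries.

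Instead, compute them from the $e_\Delta$ by finitely many steps, each defining a new variable as $x=\pm x'$ or $x=x'+x''$. By inserting copies, arrange that each variable is used at most twice. The graph of dependencies then has bounded degree, and is independent of $R$.

Draw this graph in $(0,1)^{n-2}$ with straight edges, placing $e_\Delta$ at the $\Phi$-image of the barycentre of $\Delta$ and the other vertices generically. Each point lies on boundedly many edges. After scaling by a sufficiently large $R$, each unit ball meets boundedly many edges. Subdivide the edges into steps of length about one by inserting further copies $x=x'$.

For each new variable $x$, attach a trivial 2-handle at its position. This creates a sphere, also denoted $x$. Choose the framing so that $w_2(x)$ equals $w_2$ of the class which $x$ computes. Now attach 3-handles along the spheres $x\mp x'$ or $x-x'-x''$ given by the definitions, and along the variables which compute the $z_i$. These spheres form a bounded family and have trivial normal bundles.

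The defining relations cancel the new generators in homology, and the remaining handles kill a basis of $H_2(V_1,B)$. So the final cobordism $V$ is simply connected and has $H_*(V,B)=0$. Its outgoing end $X\cup Y$ is simply connected, since all dual handles have index at least three. The h-cobordism theorem gives $B\cong X\cup Y$ relative to the boundary.

*Step 3.* Every vertex of $T_R$ has been joined to its $\Psi$-image, and $N$ is boundedly dense in $Y_0$. Moreover $\Psi$ and the identity of $Y_0$ define a coarse inverse to the inclusion of $N$. This proves (i).

In the trace of the surgeries, a loop of bounded diameter can be moved a bounded distance into the union of $Y_0$ and the mapping cylinder on the 1-skeleton of $T_R$. It can then be moved into $Y_0$, where it contracts within a bounded distance. Pushing this contraction to the outgoing boundary proves (ii). $\square$

**Proof of Proposition 2.2.** We apply the usual handle trading [M] locally, as in [Q]. Begin with a bounded handle decomposition of $Y$ on $N$. By (i), each 0-handle is joined to $N$ by a chain of boundedly many 1-handles. A forest of shortest chains has trees of bounded size. Use it to cancel the 0-handles.

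By (i) again, the core of each remaining 1-handle closes up through a bounded arc in $N$. Move this loop into the level set above the 2-handles. The manifold $Y$ is built from that level set by handles of index at least three, so by (ii) the loop contracts within a bounded region of the level set. As $n-1\ge4$, it is unknotted in such a region. Introduce a cancelling pair of handles of indices two and three, with the 2-handle attached along this loop, and cancel the 1-handle.

All 2-handles are now attached to $N$. Each attaching circle is homotopic, within a bounded region, to a bounded multiple of a meridian. By the argument just given, we can introduce a nearby cancelling pair whose 2-handle is attached along a meridian. Slide the old handle over the new one until its attaching circle is homotopic, and hence isotopic, to another nearby meridian.

Each of these stages is a bounded family of local operations, so the resulting decomposition is bounded. $\square$

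## §3 Weighted metrics on handles

We now build the metric outwards from $X$. Second fundamental forms are taken with the sign for which a Euclidean ball is convex. A constant $c_0\ge n+1$, depending only on $n$, will be fixed in the proof of Lemma 3.4.

The first lemma uses warping of the kind found in [PW].

**Lemma 3.1.** *There are constants $q_0,\Lambda$, depending only on $n$, with the following property. For any metric $g_0$ on $S^2$ with curvature at least one, and any large $R$, the manifold $D^{n-2}\times S^2$ has a weighted metric with $\mathrm{Ric}^{q_0}_f>0$ which near its boundary $\{s=1\}$ is*
$$ds^2+s^{-2}R^2(ds^2_{n-3}+g_0),\qquad f=-\Lambda\log s,\qquad s\in[1,2].$$
*The same formulas give $\mathrm{Ric}_f\ge1$ for $s\in[1/2,1]$.*

**Proof.** Consider $dt^2+v(t)^2ds^2_{n-3}+w(t)^2g_0$ for $t\in[0,1)$, where $v',w'>0$ on $(0,1)$. Near $0$ take $v=\sin t$ and $w=1+ct^2$ with $c$ small. Near $1$ take $v=w=(1-t)^{-1}$. Uniformly in $g_0$, the Ricci curvature is positive on some $[0,t_0]$, and is at least $-C(1-t)^{-2}$ everywhere.

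Let $F(t)$ be convex, zero near $0$, and equal to $-\log(1-t)$ near $1$, with $F',F''>0$ on $[t_0,1)$. Then $\nabla^2F\ge0$. On $[t_0,1)$ we have $\nabla^2F\ge c'(1-t)^{-2}$ and $|dF|\le C'(1-t)^{-1}$. Put $f=\Lambda F$, and choose first $\Lambda$ and then $q_0$ large. Finally multiply the metric by $R$, set $s=\sqrt R\,(1-t)$, and add a constant to $f$. $\square$

Call a weighted metric *admissible* along a boundary if, near that boundary, $g$ and $f$ are bounded, and $\mathrm{Ric}_f$ and the second fundamental form have positive lower bounds independent of $B$. The next two lemmas are variants of the cylinder and cap constructions in [Li] and [RT].

**Lemma 3.2.** *Let $(g,f)$ be admissible along a boundary, and let $h$ be any bounded metric on that boundary. After scaling $g$ down by a bounded factor, we can add a bounded collar with $\mathrm{Ric}_f$ uniformly positive, so that near the new boundary $\{\tau=0\}$*
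$$g=d\tau^2+e^{2\tau}h,\qquad f=F(\tau),\qquad F',F''\ge c_0. \tag{$*$}$$

**Proof.** Scale so that the boundary metric is less than $h/4$. Extend $g$ as $dt^2+g_t$ for $t\in[0,1]$, with $g_t'$ uniformly positive, and with $g_t=e^{2\tau}h$ near $\tau=t-1=0$. Extend $f$ boundedly so that it vanishes for $t\ge1/2$. Then $\mathrm{Ric}_f$ is uniformly positive on some $[0,t_0]$, and bounded below elsewhere. Since
$$\nabla^2F=F''dt^2+\tfrac12F'g_t',$$
it suffices to add to $f$ a convex function $F(t)$ which vanishes for $t\le0$ and has $F',F''$ large for $t\ge t_0$. $\square$

Note that the choice of $F$ uses only *lower* bounds for $\mathrm{Ric}_f$ and $g_t'$ on the collar.

**Lemma 3.3.** *Let $(P^p,g_P)$ have $\mathrm{Ric}\ge p-1$, where $1\le p\le n-1$, and put $\alpha=1/(32c_0)$. For all small $\epsilon$ there are functions $a,u$ on an interval $[0,s_2]$ such that $ds^2+a^2g_P$, with the weight $f_0$ given by $f_0'=-u$, has $\mathrm{Ric}_{f_0}\ge c_0-1$. Moreover:*

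*(i) $a=\epsilon\sin(s/\epsilon)$ on $[0,\epsilon]$, and $u=0$ on $[0,\epsilon/4]$;*

*(ii) on $[s_2-2,s_2]$ we have $u'=-c_0$ and $u\ge1/(16\epsilon)$, with $a=\alpha$ if $p\ge2$, and $a'=-a$ if $p=1$;*

*(iii) each derivative of $a$ and $u$ is bounded by a power of $1/\epsilon$, as is $1/a$ for $s\ge\epsilon$.*

**Proof.** Fix a function $U$ with $U=0$ on $[0,1/4]$, $U=1/8$ on $[1,\infty)$, and $0\le U'\le1/4$. Put $u=U(s/\epsilon)(\epsilon^{-1}-8c_0s)$. The radial eigenvalue of $\mathrm{Ric}_{f_0}$, and a lower bound for the other eigenvalues, are
$$-p\frac{a''}a-u'\qquad\text{and}\qquad-\frac{a''}a+(p-1)\frac{1-a'^2}{a^2}-u\frac{a'}a .$$
While $a=\epsilon\sin(s/\epsilon)$, both are at least $3/(4\epsilon^2)$, since $U(x)\cot x\le1/4$.

If $p\ge2$, follow the sine until $a'=2\epsilon$. Continue concavely with $\epsilon\le a'\le2\epsilon$, and then level off at $\alpha$ over a unit interval. We can take $s_2\le\alpha/\epsilon+4$, which gives the lower bound for $u$. The first expression is at least $c_0$. The second is at least
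$$\frac{1-4\epsilon^2}{a^2}-\frac1{4a}\ge\frac1{2\alpha^2}\ge c_0 .$$

If $p=1$, follow the sine until $a'/a=-1/2$, then let $a'/a$ decrease to $-1$, and take $s_2=3$. Here $a''/a\le1$, so the two expressions are at least $c_0-1$ and $u/2-1$.

All transitions can be made with fixed cut-off functions on intervals of length at least $\epsilon^3$. This gives (iii). $\square$

The next lemma attaches a handle while keeping the boundary convex. The handle is a thin convex spike in hyperbolic space, closed off by Lemma 3.3. Put $b_0=\alpha/4$.

**Lemma 3.4.** *Let $1\le p\le n-1$ and $m=n-1-p$. Suppose that $(*)$ holds on $\mathbb R^m\times S^p$ with $h=|dx|^2+b^2ds_p^2$. If $p\ge2$, take $b=b_0$. If $p=1$, take for $b$ a suitable number depending only on $n$ and $F$, which may be chosen arbitrarily small.*

*Then the weighted metric extends, with $\mathrm{Ric}_f>0$, over a $(p+1)$-handle attached along $\{0\}\times S^p$. The new boundary is strictly convex, and agrees with the old one where $|x|\ge3$. The framing is the product framing or, if $p=1$, either of the two framings.*

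**Proof.** Put $y=e^{-\tau}$ and $\rho=|x|$. Then $g_H=d\tau^2+e^{2\tau}|dx|^2$ is the hyperbolic metric on the upper half-space. Introduce Fermi coordinates about the $y$-axis by $e^{-2t}=\rho^2+y^2$ and $\sinh r=\rho/y$. We have $\tau=t+\log\cosh r$, and the metric in $(*)$ becomes
$$dr^2+\cosh^2r\,\big(dt^2+a(t)^2ds_p^2\big)+\sinh^2r\,ds^2_{m-1} \tag{$\dagger$}$$
with $a=be^t$. We keep this function $a$ if $p=1$. If $p\ge2$, we let it level off at $\alpha=4b$ over $1\le t\le2$, with $0\le a'/a\le1$ and with $|a''/a|$ at most an absolute constant.

*The spike.* Suppose $m\ge1$. Given a small $r_0>0$, put $\kappa=\coth^2r_0$. Choose a function $\psi$ with $\psi''>0$ and $\psi'/\rho$ non-increasing, such that
$$\psi=\kappa\rho^2\ \text{ for }\rho\le\tfrac1{2\kappa},\qquad \psi\ge2\rho^2\ \text{ for }\rho\le\tfrac12,\qquad\psi=1+\rho^2\ \text{ for }\rho\ge3 .$$
For example, take $\psi'$ to be a smoothing of $\min\{2\kappa\rho,\max(1+\beta\rho,2\rho)\}$, with $\beta$ near $3/2$ chosen so that $\psi(3)=10$. Let
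$$\Omega=\{\rho^2+y^2\ge\psi(\rho)\}.$$
This set contains $\{\tau\le0\}$, and agrees with it where $\rho\ge3$. On $\Omega\cap\{t\ge1\}$ we have $\tanh^2r\le1/2$. For $t\ge\ell:=\log(2\coth r_0)$, the set $\Omega$ is exactly the tube $\{r\le r_0\}$.

The hypersurfaces on which $\rho^2+y^2$ equals an affine function of $x$ are totally geodesic for $g_H$. As $\psi(|x|)$ has positive definite Hessian, $\Omega$ is therefore strictly convex.

The outward normal is along the gradient of $\psi(e^{-t}\tanh r)-e^{-2t}$. On $\partial\Omega$, the $r$-derivative of this function is positive. Its $t$-derivative is $2\psi-\rho\psi'\ge0$, and vanishes for $t\ge\ell$. Hence the radius $a\cosh r$ of $S^p$ increases strictly outwards, and the boundary is strictly convex in the $S^p$-directions as well.

Now extend $F$ to $\tau>0$ in any way with $F''\ge c_0$, and put $f=F(\tau)$. Where $a=be^t$, we have $\mathrm{Ric}\ge-(n-1)$ and $\nabla^2f\ge c_0$.

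In the remaining case $p\ge2$ and $t\ge1$, the warped product formulas give
$$\mathrm{Ric}\ge-Cg+(p-1)\,ds_p^2,$$
where $C$ depends only on $n$. We fix $c_0\ge C+1$. In the hyperbolic directions,
$$\nabla^2f=F''d\tau^2+F'(g_H-d\tau^2)\ge c_0\,g_H .$$
In the $S^p$-directions, $\nabla^2f$ has the eigenvalue
$$F'\big(\tanh^2r+(a'/a)\cosh^{-2}r\big)\ge0,$$
and the term $(p-1)ds_p^2$ contributes at least $1/(2\alpha^2)\ge c_0$. So $\mathrm{Ric}_f\ge1$ on the whole spike.

*The tip.* Let $g_D$ be the metric on $D^{p+1}$ given by Lemma 3.3 for $P=S^p$. On $D^{p+1}\times\mathbb R^m$ consider
$$dr^2+\cosh^2r\,g_D+\sinh^2r\,ds^2_{m-1}.$$
For the other framing when $p=1$, twist the last term by a metric connection. Take this connection to be supported in $\{s\le\epsilon\}$ and fixed up to scale, so that outside this set there is a parallel frame which does not extend over the disc.

Put $t=\ell+s_2-s$. By Lemma 3.3(ii), our metric agrees with $(\dagger)$ for $\ell\le t\le\ell+2$, provided that when $p=1$ we define $b$ by $be^\ell=a|_{s=s_2}$. On this interval $f_0$ is a quadratic function $F_0(t)$, with $F_0''=c_0$ and $F_0'\ge1/(16\epsilon)$. Use the weight $F_0(\tau)$ for $t\le\ell+1$, the weight $f_0+c_0r^2$ for $t\ge\ell+2$, and a fixed cut-off in $t$ between them.

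Along the core $\{r=0\}$, the tensor $\mathrm{Ric}_f$ equals $\mathrm{Ric}_{f_0}-m$ tangentially, and is at least $c_0-(n-1)$ normally. The connection contributes nothing there, and the mixed terms vanish by the symmetry $-1$ of $\mathbb R^m$. So $\mathrm{Ric}_f\ge1$ on the core.

The tip depends on $\epsilon$, but not on $\ell$. By Lemma 3.3(iii), there is therefore an integer $k=k(n)$ such that $\mathrm{Ric}_f>0$ on $\{r\le\epsilon^k\}$. Set $r_0=\epsilon^k$. The boundary $\{r=r_0\}$ is strictly convex. Since $\ell=O(\log(1/\epsilon))$, for small $\epsilon$ we have
$$F'(0)+c_0\ell<\frac1{16\epsilon}\le F_0'(\ell).$$
Thus $F$ can be extended, with $F''\ge c_0$, to agree with $F_0$ up to a constant for $\tau\ge\ell$. This joins the tip to the spike.

If $m=0$ there is no spike. The same argument applies with $r=0$, $t=\tau$ and $\ell=2$. $\square$

**Proof of Proposition 1.4.** Write $B=X\cup Y$ as in Proposition 2.2. The 2-handles need some care, because Lemma 3.4 chooses the length of their attaching circles only after $F$ is known.

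For small $\eta$, give $\partial E_R$ the metric
$$dz^2+\eta^2\cos^2(z/R)\,d\theta^2,\qquad |z|\le R,$$
closed off by two convex caps of size $O(\eta)$ with curvature at least $R^{-2}$. For fixed $\eta$, the caps can be chosen with bounds independent of $R$. Let $h_\eta$ be the product of this metric with $S^{n-3}(R)$. It has $\mathrm{Ric}\ge0$. Lemma 3.1 gives a weighted metric on $X$ ending in $ds^2+s^{-2}h_\eta$.

The meridians which carry 2-handles are a definite distance apart. Surround them by disjoint tubes $\{|x|\le5\}\times S^1$, independent of $\eta$, and so narrow that $|dx|^2$ is at least $16$ times the metric of $S^{n-3}(R)\times[-R,R]$. Put $b=4\eta$. Let $h$ equal $|dx|^2+b^2d\theta^2$ on $\{|x|\le4\}$ and $16h_\eta$ outside the tubes, with a fixed cut-off between. Then $h\ge16h_\eta$.

We can now carry out the proof of Lemma 3.2, without rescaling, using
$$g_t=A_1(t)h_\eta+A_2(t)h .$$
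Here $A_1,A_2\ge0$ are fixed functions with $A_2'\ge0$ and $(A_1+16A_2)'>0$. They are chosen so that the collar begins with the formulas of Lemma 3.1 and ends with $g_t=e^{2\tau}h$.

Inside the tubes, the local geometry of this collar does not depend on $\eta$. Outside them, $g_t$ is a fixed multiple of $h_\eta$. The Ricci curvature of the collar therefore has a lower bound independent of $\eta$, and so $F$ can be chosen independently of $\eta$, $R$ and $B$. Now let Lemma 3.4 determine $b$, and hence $\eta$, and attach all the 2-handles. Each is a copy of one of two fixed models, so the new boundary is admissible.

For $j=3,\dots,n$ in turn, choose a bounded metric $h$ on the current boundary which equals $|dx|^2+b_0^2ds^2_{j-1}$ on a framed tube $\{|x|\le4\}\times S^{j-1}$ about each attaching sphere. This is possible because the handle decomposition is bounded. Apply Lemma 3.2, and then apply Lemma 3.4 in all the tubes at once. The new boundary is again admissible.

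What remains of the boundary is $\partial B$. Apply Lemma 3.2 with $h=b_0^2g_P$ on each component. Then use the case $m=0$ of Lemma 3.4, with $P$ in place of $S^{n-1}$; its estimates require only $\mathrm{Ric}_P\ge n-2$. Stopping at $s=\epsilon/8$ gives the required collars, by Lemma 3.3(i).

We have $\mathrm{Ric}_f^{q_0}>0$ on $X$, since this condition is scale invariant. The metric on $Y$ was built in $n$ bounded stages. So on $Y$ we have $\mathrm{Ric}_f\ge\delta>0$ and $|df|\le C$, with $\delta$ and $C$ depending only on $n$ and $\mathcal P$. Hence $\mathrm{Ric}^q_f>0$ on all of $B$ whenever
$$q>\max\{q_0,\ C^2/\delta\}.\qquad\square$$
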